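# The nullcone of a reductive group needs dim V//G equations in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a reductive group $G$ act linearly on a polynomial ring $S$ over any field. We prove that the arithmetic rank of the nullcone ideal equals $\dim S^G$, and that this property characterizes reductive groups. The equality was known for linearly reductive groups and, case by case, for classical representations. We deduce it from a general theorem: reductive quotients preserve perverse étale cohomological dimension. The same method gives a Krull height theorem for $S^G\subseteq S$ over any Noetherian base.

## 1. Introduction

The *arithmetic rank* $\operatorname{ara} I$ of an ideal is the least number of elements generating it up to radical. For a scheme $U$, let $a(U)$ be the least number of affine open sets covering $U$. Thus $a(\operatorname{Spec}S\setminus V(I))\le \operatorname{ara} I$.

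Let $G$ be a reductive group acting linearly on $S=k[V]$, and put $R=S^G$. The *nullcone ideal* is $\mathfrak U=R_+S$. A homogeneous system of parameters of $R$ generates $\mathfrak U$ up to radical, so $\operatorname{ara}\mathfrak U\le\dim R$. Can fewer equations suffice if they need not be invariant?

### Previous results

If $G$ is linearly reductive, the answer is no. The Reynolds operator splits $R\subseteq S$, so $H^{\dim R}_{\mathfrak U}(S)\neq0$ [JPSW, Theorem 1.1]. In positive characteristic, however, the only connected linearly reductive groups are tori. Even for classical representations, the splitting typically fails and this local cohomology module vanishes [HJPS, JPSW, BMM].

In positive characteristic, $\operatorname{ara}\mathfrak U=\dim R$ has been proved for these families:

- $\mathrm{SL}_t$ on copies of the standard representation, by Bruns and Schwänzl [BS];
- the classical actions of $\mathrm{GL}_t$, $\mathrm O_t$ and $\mathrm{Sp}_{2t}$ in characteristic $\ne2$, by Jeffries, Pandey, Singh and Walther [JPSW];
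- $\mathrm{SL}_t$ on vectors and one covector, by Batavia, Mohana Sundaram, Murray and Pandey [BMMP];
- the remaining classical actions on vectors and covectors in characteristic $\neq 2$, by Batavia, Maithani and Mohana Sundaram [BMM].

These results rest on explicit computations of étale cohomology for the family in question. A related Pfaffian family is treated in [BPW].

### New results

Over a field, *reductive* means smooth and affine with reductive identity component. Over a ring, it means smooth and affine, with $G^\circ$ reductive and $G/G^\circ$ finite. All actions are algebraic.

**Theorem A.** *Let $k$ be any field, and let $S=\bigoplus_{n\ge0}S_n$ be a finitely generated $k$-algebra with $S_0=k$. Let a reductive group $G$ act on $S$ preserving degrees. Put $R=S^G$ and $\mathfrak U=R_+S$, and let $\widehat S$ be the completion of $S$ at $S_+$. Then*
$$\operatorname{ara}\mathfrak U=\operatorname{ara}(\mathfrak U\widehat S)=a(\operatorname{Spec}S\setminus V(\mathfrak U))=\dim R.$$

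This covers every representation of every reductive group in every characteristic. The ring $S$ may be singular, and even formal power series cannot define the nullcone with fewer equations.

The lower bound extends to all ideals of $R$, and to mixed characteristic.

**Theorem B (height theorem).** *Let $R$ be a Noetherian ring and $G$ a reductive group scheme over $R$. Let $G$ act on a finitely generated $R$-algebra $S$ with $S^G=R$. Let $I\subseteq R$ be an ideal, $R'$ a Noetherian $R$-algebra (for example $R'=R$), and $\mathfrak p$ a minimal prime of $IR'$. Then*
$$\operatorname{ht}\mathfrak p\le a(\operatorname{Spec}S\setminus V(IS))\le\operatorname{ara}(IS).$$

For trivial $G$, this contains Krull's height theorem.

Both results come from a substitute for the Reynolds operator. Let $X$ be separated and of finite type over an algebraically closed field $k$, and let $\ell\ne\operatorname{char}k$ be a prime. Define
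$$c(X)=\sup\{\,i-\dim\operatorname{supp}F : H^i_{\text{ét}}(X,F)\ne0\,\},$$
where $F$ ranges over constructible $\mathbb F_\ell$-sheaves. This is the cohomological dimension of $X$ for perverse sheaves. It satisfies $c(X)\le a(X)-1$.

Recall that an invariant morphism $\pi:Y\to X$ is a *good quotient* if it is affine and $\mathcal O_X=(\pi_*\mathcal O_Y)^G$.

**Theorem C.** *Let $\pi:Y\to X$ be a good quotient by a reductive group, with $X$ and $Y$ separated and of finite type over an algebraically closed field. Then $c(Y)=c(X)$.*

The analogue for coherent cohomological dimension is false in positive characteristic, by the vanishing results mentioned above.

Finally, reductivity is necessary.

**Theorem D.** *Let $G$ be a smooth affine group over an algebraically closed field $k$. Then $G$ is reductive if and only if $\operatorname{ara}\big(k[V]^G_+\,k[V]\big)=\operatorname{trdeg}_k k[V]^G$ for every finite-dimensional representation $V$.*

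### Method

In §2 we show that, after a proper surjective base change $Z\to X$, the space $Y$ receives a map from a $G$-torsor over $Z$. A reductive group of dimension $g$ has nonzero cohomology in degree $g$, the largest degree possible for an affine variety of that dimension. In §3 we use integration along the torsor to lift the extremal cohomology classes of $X$ to $Y$. No description of the nullcone is needed.

The use of étale cohomology to bound arithmetic rank follows [BS]. The auxiliary flag variety in §2 is a device of Seshadri [S1].

## 2. Lifting a quotient to a torsor

Throughout this section, $G$ is a split connected reductive group scheme over $\mathbb Z$, with split maximal torus $T$, Borel subgroup $B\supseteq T$, and relative dimension $g$.

We use five known results. In the first three, $D$ is a finitely generated algebra over a Noetherian ring $C$, with a $C$-linear $G$-action. For these see [S2], [FvdK] and [Al, Main Theorem and §9].

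- **(G1)** The ring $D^G$ is finitely generated over $C$.
- **(G2)** If $D\to D'$ is an equivariant surjection, every element of $D'^G$ has a positive power in the image of $D^G$.
- **(G3)** The map $[\operatorname{Spec}D/G]\to\operatorname{Spec}D^G$ is surjective and universally closed. Each geometric fibre of $\operatorname{Spec}D\to\operatorname{Spec}D^G$ contains exactly one closed orbit.
- **(G4)** Over an algebraically closed field, if $H\subseteq G$ is a smooth closed subgroup and $G/H$ is affine, then $H$ is reductive [Ri].
- **(G5)** An algebraic stack of finite type over a Noetherian scheme, with separated quasi-finite diagonal, admits a finite surjection from a scheme [EHKV, Theorem 2.7].

**Proposition 2.1.** *Let $X$ be a separated Noetherian scheme. Let $\pi:Y\to X$ be affine and of finite type, with $G$ acting on $Y$ over $X$. Suppose that $\operatorname{Spec}_X(\pi_*\mathcal O_Y)^G\to X$ is finite and surjective. Then there exist a proper surjection $\rho:Z\to X$, a $G$-torsor $q:E\to Z$, and an equivariant map $f:E\to Y$ with $\pi f=\rho q$.*

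*Proof.* Choose a closed embedding $G\subseteq \mathrm{SL}_{n-1}\subseteq\mathrm{SL}_n$ over $\mathbb Z$. Let $\mathbb P$ be the projective space of $n\times n$ matrices, with $G$ acting by left multiplication. The determinant is an invariant section of $\mathcal O(n)$, and $G$ is a closed subscheme of the affine open set $\mathbb P_{\det}=\mathrm{PGL}_n$. Put
$$P=\mathbb P\times G/B,\qquad Q=Y\times_{\mathbb Z}P .$$

*Step 1: a finite set of cocharacters.* The scheme $Q$ has a finite cover by $T$-stable affine open sets. Each of their coordinate rings is generated, over a ring of $T$-invariants, by finitely many $T$-eigenvectors. The $T$-stabilizer of a geometric point is the intersection of the kernels of the weights of those generators that do not vanish there.

Hence only finitely many $T$-stabilizers occur. Choose a finite set $\Sigma$ of nonzero cocharacters of $T$ such that every geometric point with infinite $T$-stabilizer is fixed by some $\lambda\in\Sigma$.

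*Step 2: a linearization.* Choose a regular dominant character $\chi$ with $\langle w\chi,\lambda\rangle\ne0$ for all $\lambda\in\Sigma$ and all $w$ in the Weyl group. Let $L_\chi$ be the corresponding ample linearized bundle on $G/B$. Replacing $\chi$ by a multiple, assume that $L_\chi$ is globally generated. Choose a section $s$ that generates $L_\chi$ along the base point $b_0\in(G/B)(\mathbb Z)$.

The rule $\gamma\mapsto \gamma s$ defines an invariant $\sigma\in\mathcal O(G)\otimes H^0(L_\chi)$. Apply (G2) to
$$\mathcal O(\mathrm{PGL}_n)\otimes\bigoplus_{m\ge0}H^0(L_\chi^m)\longrightarrow\mathcal O(G)\otimes\bigoplus_{m\ge0}H^0(L_\chi^m).$$
Some power $\sigma^m$ lifts to an invariant $\tilde\sigma$, which we may take homogeneous of degree $m$. For all large $N$, the product $\det^N\tilde\sigma$ extends to an invariant section of the ample bundle
$$L=\mathcal O(nN)\boxtimes L_\chi^m$$
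on $P$. This section vanishes nowhere along $p_0=(1,b_0)\in P(\mathbb Z)$. Fix such an $N$ with $nN>m|\langle w\chi,\lambda\rangle|$ for all $w$ and all $\lambda\in\Sigma$.

Suppose that $\lambda\in\Sigma$ fixes a geometric point of $P$. Its weight on $L_\chi$ there is $\pm\langle w\chi,\lambda\rangle$ for some $w$. Indeed, the weight is locally constant on $(G/B)^\lambda$, and each component of this locus contains a $T$-fixed point. The weight on $\mathcal O(nN)$ is a multiple of $nN$. So the weight of $\lambda$ on $L$ is nonzero.

*Step 3: the semistable locus.* Put
$$\mathcal R=\bigoplus_{j\ge0}\big(\pi_*\mathcal O_Y\otimes H^0(P,L^j)\big)^G,\qquad \overline X=\operatorname{Proj}_X\mathcal R .$$
By (G1), $\mathcal R$ is finitely generated. By hypothesis, $\mathcal R_0$ is finite over $\mathcal O_X$. So $\overline X\to X$ is proper.

Let $Q^{ss}\subseteq Q$ be the union of the nonvanishing loci of the homogeneous local sections of $\mathcal R_+$. The natural map $\psi:Q^{ss}\to\overline X$ is affine, and is locally of the form $\operatorname{Spec}D\to\operatorname{Spec}D^G$. By Step 2, $Q^{ss}$ contains $Y\times p_0$. Since $Y\to X$ is surjective by (G3), so is $\overline X\to X$.

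*Step 4: stabilizers on $Q^{ss}$ are finite.* Let $z$ be a geometric point of $Q^{ss}$. If its stabilizer contained a nontrivial torus, a translate of $z$ would be fixed by some $\lambda\in\Sigma$. By Step 2, every invariant section of positive degree would vanish there, contradicting semistability.

Suppose now that the orbit of $z$ is closed in its geometric fibre of $\psi$. Then the orbit is affine, and so is its finite cover $G/(G_z)_{\rm red}$. By (G4), $(G_z)_{\rm red}$ is reductive. It contains no nontrivial torus, so it is finite.

Thus closed orbits have dimension $g$. A non-closed orbit would have a closed orbit of smaller dimension in its closure. Therefore all orbits are closed in their fibres, and all stabilizers are finite.

*Step 5: a finite cover.* The stack $[Q^{ss}/G]$ has affine quasi-finite diagonal. By (G5), there is a finite surjection $Z\to[Q^{ss}/G]$ from a scheme. It corresponds to a $G$-torsor $q:E\to Z$ with a finite equivariant map $E\to Q^{ss}$. The map $Z\to\overline X$ is of finite type, and it is surjective and universally closed by (G3).

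To see that it is separated, note that $E$ is affine over $\overline X$. Let $Z'$ be the relative spectrum over $\overline X$ of the invariants of $\mathcal O_E$. The map $E\to Z'$ factors through $Z$. Since $G$ acts freely on $E$, all orbits in a geometric fibre of $E\to Z'$ are closed. By (G3), each such fibre is a single orbit. Thus $Z\to Z'$ is a radicial morphism of schemes, and hence separated. Also $Z'\to\overline X$ is affine.

So $\rho:Z\to\overline X\to X$ is proper and surjective. Take $f$ to be the composite $E\to Q^{ss}\to Y$. ∎

Call a morphism $\pi:Y\to X$ **torsor-split** if there exist a split connected reductive group $G$, a proper surjection $\rho:Z\to X$, a $G$-torsor $q:E\to Z$, and a map $f:E\to Y$ with $\pi f=\rho q$. This property is preserved by arbitrary base change. It is also preserved by composing with a proper surjection $X\to X'$.

## 3. Cohomological dimension

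### 3.1 Setting

Let $A$ be a complete Noetherian local ring with algebraically closed residue field. For Theorems A and C, only the case where $A$ is a field is needed.

Fix a prime $\ell$ invertible in $A$, put $\Lambda=\mathbb F_\ell$, and trivialize Tate twists. In this section, schemes are separated and of finite type over $A$. Sheaves are constructible étale $\Lambda$-sheaves, and complexes lie in $D^b_c$.

For a point $x$ lying over $\mathfrak p\in\operatorname{Spec}A$, put
$$\delta(x)=\dim A/\mathfrak p+\operatorname{trdeg}_{\kappa(\mathfrak p)}\kappa(x).$$
This is a nonnegative dimension function; in particular, it drops strictly under proper specialization. Over a field, $\delta(x)=\dim\overline{\{x\}}$. For a sheaf $F$ and a complex $K$, put
$$\delta(F)=\sup\{\delta(x):F_{\bar x}\ne0\},\qquad \delta(K)=\max_i\big(i+\delta(\mathcal H^iK)\big).$$

Direct images preserve $D^b_c$ [ILO, Exp. XIII]. The affine vanishing theorem states that $\delta(R^ih_*F)\le\delta(F)-i$ for every affine morphism $h$. It is due to Artin over a field [SGA4, XIV.3.1], and to Gabber in general [ILO, Exp. XV]. By the hypercohomology spectral sequence,
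$$\delta(Rh_*K)\le\delta(K)\qquad\text{for affine }h. \tag{1}$$

Define $c(X)=\sup\{i-\delta(F):H^i(X,F)\ne0\}$. The hypercohomology spectral sequence also gives
$$H^i(X,K)=0\qquad\text{for } i>c(X)+\delta(K). \tag{2}$$

If $X$ is affine, apply (1) to $X\to\operatorname{Spec}A$ and take the stalk at the closed point. This gives $c(X)\le0$. The Mayer–Vietoris spectral sequence of an affine cover then gives, for every $X$,
$$c(X)\le a(X)-1. \tag{3}$$

### 3.2 Integration along a torsor

**Lemma 3.1.** *Let $q:E\to Z$ be a torsor under a split connected reductive group $G$ of dimension $g$. For every sheaf $F$ on $Z$, there is a morphism $Rq_*q^*F[g]\to F$ that is an isomorphism on $\mathcal H^0$.*

*Proof.* Let $r$ be the rank of $G$ and $\nu=\dim G/B$, so that $g=2\nu+r$. Let $B_u$ be the unipotent radical of $B$. Factor $q$ as
$$E\longrightarrow E/B_u\longrightarrow E/B\xrightarrow{\ p\ }Z,$$
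and write $h:E\to E/B$ for the composite of the first two maps.

The first map is étale locally an affine space bundle, so pullback followed by derived pushforward along it is the identity. The second is a tower of $r$ torsors under $\mathbb G_m$. For each such torsor $t$ and each sheaf $F'$ on its base, there is a Gysin triangle
$$F'\to Rt_*t^*F'\to F'[-1]\to .$$
Induction along the tower gives a triangle
$$J\to Rh_*q^*F\to p^*F[-r]\to,$$
where $J$ is an iterated extension of complexes $p^*F[-i]$ with $0\le i<r$.

The map $p$ is smooth and proper, with connected fibres of dimension $\nu$. So $Rp_*p^*F$ lies in degrees $\le2\nu$, and its cohomology in degree $2\nu$ is $F$. Therefore $Rp_*J$ lies in degrees $<g$. It follows that $Rq_*q^*F$ lies in degrees $\le g$ and that $R^gq_*q^*F\cong F$. Truncation gives the required morphism. ∎

### 3.3 The comparison theorem

**Theorem 3.2.** *If $\pi:Y\to X$ is affine and torsor-split, then $c(Y)=c(X)$.*

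*Proof.* The inequality $c(Y)\le c(X)$ follows from (1) and (2).

For the reverse inequality, assume $X\neq\emptyset$. Then $c=c(X)$ is an integer. Call a nonzero sheaf $F$ *extremal* if $H^{c+\delta(F)}(X,F)\ne0$. Let $e$ be the least value of $\delta(F)$ among extremal sheaves. We construct a complex $K$ on $Y$ with
$$\delta(K)\le e,\qquad H^{c+e}(Y,K)\ne0. \tag{4}$$
By (2), this gives $c(Y)\ge c$.

*Step 1: choosing $F$.* Every sheaf has a finite filtration with quotients $j_!L$, where $j:X_0\to X$ is a locally closed immersion, $X_0$ is integral, and $L$ is locally constant. Apply this to an extremal sheaf with $\delta=e$. Some quotient $F=j_!L$ has $H^{c+e}(X,F)\ne0$. The definition of $c$ forces $\delta(F)=e$.

Let $\eta$ be the generic point of $X_0$, and let $X_1$ be its closure in $X$. Then $\delta(\eta)=e$, and all other points of $X_1$ have $\delta<e$.

We may shrink $X_0$ to any dense open subset. Doing so replaces $F$ by a subsheaf $F'$ with $\delta(F/F')<e$. Hence $H^{c+e}(X,F/F')=0$, and $H^{c+e}(X,F')$ is still nonzero.

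*Step 2: a vanishing statement.* We claim:

$(*)$ *If $C$ is a complex supported on $X_1$, with $\delta(C)\le e$ and $\mathcal H^0(C)_{\bar\eta}=0$, then $H^{c+e}(X,C)=0$.*

It suffices to show that $H^{c+e-i}(X,\mathcal H^iC)=0$ for every $i$. Put $e'=\delta(\mathcal H^iC)$, so that $e'\le\min(e,e-i)$. If $e'<e-i$, the group vanishes by the definition of $c$.

If $e'=e-i$, then $i\ge0$, and $i=0$ is excluded by the hypothesis at $\eta$. So $e'<e$. The group is then $H^{c+e'}(X,\mathcal H^iC)$, which vanishes by the minimality of $e$. This proves $(*)$.

*Step 3: making $Z$ generically finite.* Take $G,\rho,q,f$ as in the definition of torsor-split, and put $g=\dim G$. Choose a closed point of the fibre $Z_\eta$. Replace $Z$ by the reduced closure of this point, and restrict $E$ accordingly. Now $\rho$ is proper, has image $X_1$, and is generically finite over $X_1$.

Let $Z_0,E_0,Y_0$ be the inverse images of $X_0$. After shrinking $X_0$, the map $\rho_0:Z_0\to X_0$ is a finite universal homeomorphism followed by a finite étale surjection. Summation over the fibres of the étale map gives a surjection $\rho_{0*}\rho_0^*L\to L$. By proper base change, we obtain a surjection of sheaves
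$$R\rho_*\rho^*F=j_!\rho_{0*}\rho_0^*L\longrightarrow F. \tag{5}$$

*Step 4: the complex $K$.* Put $M=q^*\rho^*F[g]$. The largest value of $\delta$ on $E_0$ is $e+g$, so $\delta(M)=e$.

The scheme $E_0$ is affine over $X_0$, and $Y_0$ is separated over $X_0$. Hence the restriction $f_0:E_0\to Y_0$ of $f$ is affine. Let $j':Y_0\to Y$ be the inclusion, and define
$$K=j'_!\,Rf_{0*}(M|_{E_0}).$$
Applying (1) to $f_0$ and then to $\pi$ gives $\delta(K)\le e$ and $\delta(R\pi_*K)\le e$.

The map $f$ factors through the closed subscheme $\pi^{-1}(X_1)$, in which $Y_0$ is open. Adjunction therefore gives a morphism $K\to Rf_*M$. It is an isomorphism away from $\pi^{-1}(X_1\setminus X_0)$. Combining it with Lemma 3.1 and (5), we get
$$\tau:\ R\pi_*K\longrightarrow R\pi_*Rf_*M=R\rho_*Rq_*M\longrightarrow R\rho_*\rho^*F\longrightarrow F .$$

Near $\eta$, the first arrow is an isomorphism. The second is an isomorphism on $\mathcal H^0$ there, because $\rho_0$ is finite. The third is surjective. So $\mathcal H^0(\tau)$ is surjective at $\eta$.

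*Step 5: conclusion.* Let $C$ be the cone of $\tau$. It is supported on $X_1$, and $\delta(C)\le e$. Since $\delta(R\pi_*K)\le e$, we have $\mathcal H^1(R\pi_*K)_{\bar\eta}=0$. Together with Step 4, this gives $\mathcal H^0(C)_{\bar\eta}=0$.

By $(*)$, the map
$$H^{c+e}(Y,K)\longrightarrow H^{c+e}(X,F)$$
is surjective. Its target is nonzero, which proves (4). ∎

**Remark 3.3.** Suppose that $G$ acts on $Y$ over $X$ and that $f$ is equivariant, as in Proposition 2.1. Then $K$ is *weakly equivariant*: its pullbacks under the action and the projection $G\times Y\to Y$ are isomorphic. Indeed, $M$ has this property because it comes from $Z$. Extension by zero along invariant immersions preserves the property. So does direct image along equivariant maps, by smooth base change.

## 4. Proofs of Theorems A, B and C

### Proof of Theorem C

The group $G^\circ$ is the base change of a split reductive group over $\mathbb Z$. The algebra $(\pi_*\mathcal O_Y)^{G^\circ}$ is finitely generated, and is integral over its $G/G^\circ$-invariants $\mathcal O_X$. So Proposition 2.1 shows that $\pi$ is torsor-split. Apply Theorem 3.2. ∎

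### Proof of Theorem A

Put $d=\dim R$, $Y=\operatorname{Spec}S$ and $U=Y\setminus V(\mathfrak U)$. A homogeneous system of parameters of $R$ shows that the first three numbers in the theorem are at most $d$. So assume $d\ge1$.

Invariants commute with field extension, and those three numbers cannot increase under it. We may therefore assume that $k$ is algebraically closed. We may also assume that $G$ is connected, since $S^{G^\circ}$ is finite over $R$ and defines the same nullcone.

*Polynomial equations.* The grading gives an action of $G\times\mathbb G_m$ on $Y$. The map
$$U\longrightarrow X=\operatorname{Proj}R$$
is a good quotient by this group. Indeed, for homogeneous $h\in R_+$, the preimage of $D_+(h)$ is $\operatorname{Spec}S_h$, and its ring of invariants is $(R_h)_0$.

The scheme $X$ is projective of dimension $d-1$, so $H^{2d-2}(X,\Lambda)\ne0$. Thus $c(X)\ge d-1$. By (3) and Theorem C,
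$$\operatorname{ara}\mathfrak U\ \ge\ a(U)\ \ge\ c(U)+1\ =\ c(X)+1\ \ge\ d .$$

*Formal equations.* By (4) and Remark 3.3, there are a weakly $\mathbb G_m$-equivariant complex $K$ on $U$ and an integer $i$ with
$$H^i(U,K)\ne0,\qquad i\ge d-1+\delta(K).$$
Let $o\in Y$ be the vertex, and let $K'$ be the derived direct image of $K$ on $Y$. We recall the standard contraction argument showing that $R\Gamma(Y,K')\cong K'_o$.

Let $K''$ be the extension by zero of $K'|_{Y\setminus o}$. The scaling action extends to a map $\mu:\mathbb A^1\times Y\to Y$ sending $0\times Y$ to $o$. By weak equivariance,
$$\mu^*K''\cong (v_!\Lambda)\boxtimes K'',\qquad v:\mathbb G_m\hookrightarrow\mathbb A^1 .$$
Since $R\Gamma(\mathbb A^1,v_!\Lambda)=0$, the Künneth formula gives $R\Gamma(\mathbb A^1\times Y,\mu^*K'')=0$. The map $\mu$ has a section, so $R\Gamma(Y,K'')=0$, as required.

Consequently,
$$0\ne H^i(U,K)=\varinjlim_{Y'} H^i(U\times_YY',K), \tag{6}$$
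where $Y'$ runs over the affine étale neighbourhoods of $o$.

Put $r=\operatorname{ara}(\mathfrak U\widehat S)$, and let $h_1,\dots,h_m$ generate $\mathfrak U$. After taking powers, the $r$ radical generators lie in $\mathfrak U\widehat S$. So for some $N$ the polynomial system
$$h_j^N=\sum_{\alpha=1}^r y_{j\alpha}\Big(\sum_{l=1}^m x_{\alpha l}h_l\Big),\qquad 1\le j\le m,$$
has a solution $(x,y)$ in $\widehat S$. By Artin approximation [Ar], it has a solution in the henselization of $S$ at $o$.

Hence $a(U\times_YY')\le r$ for all sufficiently small $Y'$. By (2), (3) and (6), we get $i\le r-1+\delta(K)$. Therefore $r\ge d$. ∎

### Proof of Theorem B

Put $h=\operatorname{ht}\mathfrak p$ and $U=\operatorname{Spec}S\setminus V(IS)$. We may assume $h\ge1$.

Take a flat Noetherian local extension of $R'_{\mathfrak p}$ with algebraically closed residue field and with maximal ideal generated by $\mathfrak p$. Complete it, and divide by a minimal prime of maximal dimension. This gives a map $R\to D$, where $D$ is a complete local domain of dimension $h$ and $ID$ is primary to the maximal ideal. By Cohen's structure theorem, $D$ is finite over a complete regular local subring $A$ with the same residue field.

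Since $D$ is strictly henselian, $R\to D$ factors through an étale $R$-algebra $R_1$ over which $G^\circ$ is split and $G/G^\circ$ is constant. Put $S_1=S\otimes_RR_1$. Flat base change gives $S_1^G=R_1$. So $S_1^{G^\circ}$ is an integral extension of $R_1$, and it is finite by (G1). By Proposition 2.1, $\operatorname{Spec}S_1\to\operatorname{Spec}R_1$ is torsor-split.

Let $X'$ and $X$ be the punctured spectra of $D$ and $A$. The map $X'\to X$ is finite and surjective. Hence the composite
$$Y=\operatorname{Spec}S\times_{\operatorname{Spec}R}X'\longrightarrow X'\longrightarrow X$$
is affine and torsor-split. Theorem 3.2, over the base $A$, gives $c(Y)=c(X)$.

By absolute purity [ILO, Exp. XVI], $H^{2h}_{\mathfrak m_A}(\operatorname{Spec}A,\Lambda)\cong\Lambda$. Since $A$ is strictly henselian, it follows that $H^{2h-1}(X,\Lambda)\ne0$. As $\delta(\Lambda_X)=h$, we obtain $c(X)\ge h-1$.

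Finally, $Y$ is the preimage of $U$ under the affine map $\operatorname{Spec}(S\otimes_RD)\to\operatorname{Spec}S$. Therefore
$$a(U)\ge a(Y)\ge c(Y)+1\ge h. \qquad ∎$$

## 5. Proof of Theorem D

One implication is Theorem A. For the other, suppose that the unipotent radical $N$ of $G$ is nontrivial.

Let $V_1$ be a faithful representation, and put $V'=V_1^N$. Define $V_2\supseteq V'$ by $V_2/V'=(V_1/V')^N$, and put $V''=V_2/V'$. This space is nonzero, since $V'\ne V_1$ and $N$ is unipotent.

Let $W\subseteq\operatorname{Hom}(V'',V_2)$ consist of the maps $\phi$ whose composite with $V_2\to V''$ is a scalar, written $x(\phi)$. Then $W$ is a $G$-module and $x$ is an invariant linear form. The group $N$ acts trivially on $M=\ker x=\operatorname{Hom}(V'',V')$.

Choose $w_1\in W$ with $x(w_1)=1$. Its image is not contained in $V'$, so $N$ does not fix $w_1$. Since $N$ is connected, the orbit $Nw_1\subseteq x^{-1}(1)$ has positive dimension. So the cone $C=\overline{k^*\cdot Nw_1}$ has dimension at least $2$. It therefore contains a nonzero vector $w_0$ with $x(w_0)=0$.

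Put $b=\dim W$, choose $n>b^2+1$, and let
$$V=(W\otimes k^n)\oplus(\det W)^{-1}.$$
The maximal minors on $W\otimes k^n$, multiplied by the last coordinate, are invariants. Hence
$$\operatorname{trdeg}k[V]^G\ge b(n-b)+1 .$$

Let $h\in k[V]^G$, $y\in M\otimes k^n$, $\alpha\in k^n$ and $z\in(\det W)^{-1}$. Invariance under $N$ gives
$$h(y+w\otimes\alpha,\ z)=h(y+x(w)w_1\otimes\alpha,\ z)$$
for all $w\in k^*\cdot Nw_1$, and hence for all $w\in C$. In particular, $h(y+w_0\otimes\alpha,z)=h(y,z)$.

The nullcone lies in $(M\otimes k^n)\oplus(\det W)^{-1}$, because the $n$ copies of $x$ are invariant. So it is stable under translation by the $n$-dimensional space $w_0\otimes k^n$. It is thus the preimage of a closed subset of an affine space of dimension $nb+1-n$.

By Kronecker's theorem, a closed subset of $\mathbb A^s$ is cut out by $s+1$ equations. Therefore
$$\operatorname{ara}\mathfrak U\le nb+2-n<b(n-b)+1\le\operatorname{trdeg}k[V]^G. \qquad ∎$$

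## 6. Examples

In this section $k$ is algebraically closed, of any characteristic unless stated otherwise. We set $\binom a2=0$ for $a<2$.

**6.1 Matrix tuples and forms.** Theorem A, with the standard dimensions of the quotients, gives the following arithmetic ranks.

| Nullcone | Group | Arithmetic rank |
|---|---|---|
| $m$-tuples of $n\times n$ matrices generating a nilpotent algebra, $m\ge2$ | $\mathrm{GL}_n$ | $(m-1)n^2+1$ |
| $m$-tuples of $n\times n$ matrices of noncommutative rank $<n$, $m\ge3$ | $\mathrm{SL}_n\times\mathrm{SL}_n$ | $(m-2)n^2+2$ |
| Hilbert's null forms of degree $e\ge3$ in $n\ge2$ variables | $\mathrm{SL}_n$ | $\binom{n+e-1}{e}-n^2+1$ |

**6.2 Classical nullcones in characteristic two.** The descriptions of the invariants of $\mathrm{GL}$, $\mathrm{SL}$ and $\mathrm{Sp}$ in [DP] are characteristic free. So the corresponding arithmetic rank formulas of [JPSW] and [BMM] hold in characteristic two as well.

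For a generic $t\times n$ matrix $Y$, it is noted in [JPSW] that the formula for $I_1(Y^{\rm tr}Y)$ can change in characteristic two. In that characteristic the value is
$$\operatorname{ara} I_1(Y^{\rm tr}Y)=\binom{n+1}2-\binom{n-2s}2,\qquad s=\left\lfloor\frac{t-1}2\right\rfloor .$$

To see this, put $\epsilon(v)=\sum v_i$, so that $v^{\rm tr}v=\epsilon(v)^2$. The dot product is alternating of rank $2s$ on $\ker\epsilon$. Write $k^t=k\oplus H\oplus H_0$, where $\ker\epsilon=H\oplus H_0$, the space $H$ is symplectic, and $H_0$ is the radical.

Let $\mathrm{Sp}(H)\times\mathbb G_m$ act on $k^t$, with $\mathbb G_m$ scaling $H_0$. The zero set of $I_1(Y^{\rm tr}Y)$ is the nullcone of $(k^t)^n$. The invariant ring has dimension $n+\binom n2-\binom{n-2s}2$, so Theorem A gives the formula.

**6.3 Mixed characteristic.** Let a split reductive group act linearly on $S=\mathbb Z[x_1,\dots,x_n]$. Put $R=S^G$ and $d=\dim (R\otimes\mathbb Q)$. For every prime $p$,
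$$\operatorname{ara}(pS+R_+S)=d+1 .$$
The ideal $pR+R_+$ has height $d+1$, so Theorem B gives the lower bound. For the upper bound, take $p$ together with lifts of a homogeneous system of parameters of $R/pR$.
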